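# Optimal rates of convergence over solid parameter spaces under arbitrary norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimax rates for structured matrices have been obtained one parameter space and one loss at a time. We give a single formula for the rate in the Gaussian model. It applies to every parameter space in $\mathbb R^N$ that is closed under shrinking of coordinates, convex or not, and to every norm. The minimax risk equals, up to a factor $N^{o(1)}$, the smallest radius of the intersection of the difference set with a symmetric convex set of Gaussian measure one half. A minimum distance estimator attains this rate. For norms of type 2, including the operator norm, the factor is polylogarithmic. The main step is the lower bound, which converts an arbitrary sub-Gaussian perturbation into a least favorable mixture. The formula carries over to covariance matrix estimation whenever the number of possibly nonzero entries per row is at most of the order of the sample size.

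## 1. Introduction

Cai, Zhang and Zhou (2010) determined the minimax rates for bandable covariance matrices. They found that the operator and Frobenius norms call for different estimators and different lower bounds. Sparse matrices then required another lower bound technique (Cai and Zhou, 2012). Further classes and losses have been treated individually; see Ma and Wu (2015), Cai, Ren and Zhou (2016) and Al-Ghattas et al. (2024). This raises a general question: given a structural assumption and a loss, what determines the rate?

We study it first in the model
$$Y=\theta+\sigma G,\qquad G\sim N(0,I_N),\qquad \theta\in\Theta ,\tag{1}$$
where the coordinates may be the entries of a vector, matrix or tensor. The loss is an arbitrary seminorm $\|\cdot\|$. The set $\Theta$ is compact and *solid*: if $\theta\in\Theta$ and $|\theta'_e|\le|\theta_e|$ for every coordinate $e$, then $\theta'\in\Theta$. The entrywise conditions defining bandable, sparse, group sparse and graph-supported matrices are all solid. So is any union of such classes, for instance over unknown orderings of the variables. Many of these sets are far from convex.

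General answers are known for special losses. Under Euclidean loss the rate is governed by local entropy (Birgé, 1983; Yang and Barron, 1999; Neykov, 2023; Prasadan and Neykov, 2025). Donoho, Liu and MacGibbon (1990) treated solid, quadratically convex sets under that loss. For a linear functional, the rate is a modulus of continuity over convex sets (Donoho, 1994), and Cai and Low (2004) studied finite unions of them. For more general norms, Juditsky and Nemirovski (2020) proved near-optimality of polyhedral estimates under geometric assumptions on both the convex set and the norm. We know of no general result for nonconvex sets under arbitrary norms.

Let $\mathcal B$ be the family of closed symmetric convex sets $B\subset\mathbb R^N$ with $\mathbb P(G\in B)\ge1/2$. Define
$$r(B)=\sup\{\|\Delta\|:\Delta\in(\Theta-\Theta)\cap\sigma B\},\qquad w=w(\Theta,\sigma)=\inf_{B\in\mathcal B}r(B).\tag{2}$$
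Write $L=1+\log N$. Throughout, $c$ and $C$ denote positive universal constants.

**Theorem 1.** *For every compact solid $\Theta\subset\mathbb R^N$, every seminorm and every $\sigma>0$,*
$$e^{-C\sqrt L}\,w^2\le\inf_{\hat\theta}\sup_{\theta\in\Theta}\mathbb E\|\hat\theta-\theta\|^2\le Cw^2 .$$

Since $e^{C\sqrt L}=N^{o(1)}$, the theorem identifies the exponent of the rate in every such problem. It also shows that linear statistics suffice, because the optimal estimator uses the data only through a supremum of linear forms in the residual. Without solidity, this can fail by a power of $N$.

The difficulty is the lower bound. In a nonconvex class, nonlinear statistics can reveal a parameter that no linear statistic detects. We remove this source of information by deleting mass from the prior until each coordinate has a fixed sign, while preserving the mean and the sub-Gaussian tails. For priors with fixed signs, control of linear statistics turns out to control the whole likelihood ratio. A recursion over information levels then handles an arbitrary norm.

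Section 2 describes the estimator. Section 3 proves Theorem 1 and discusses its consequences. Section 4 sharpens the result for norms of type 2, and Section 5 treats covariance matrices. The auxiliary lemmas are proved in Section 6.

## 2. Methodology

We write $|x|_2$ for the Euclidean norm, $|x|$ for the vector of absolute values, $D(\nu\|\mu)$ for the Kullback–Leibler divergence and $I(\cdot\,;\cdot)$ for mutual information. A random vector $\xi$ is *$\tau$-sub-Gaussian* if $\mathbb Ee^{\langle t,\xi\rangle}\le e^{\tau^2|t|_2^2/2}$ for all $t$. We write $\xi\preceq\xi'$ if $\mathbb Ef(\xi)\le\mathbb Ef(\xi')$ for all convex $f$. We use the following known results.

- **(F1)** There is a universal $C_0\geq1$ such that $\xi\preceq C_0\tau G$ for every $\tau$-sub-Gaussian $\xi$. This is van Handel's (2025) form of the comparison theorem of Talagrand (1987), based on a tensorization argument of J. Liu.
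- **(F2)** If $|b_i-b_j|_2\le|a_i-a_j|_2$ for all $i,j$, then $\mathbb E\max_i(\langle b_i,G\rangle+m_i)\le\mathbb E\max_i(\langle a_i,G\rangle+m_i)$ for all real $m_i$ (Vitale, 2000).
- **(F3)** If $\xi$ has law $\mu$ and mean $x$, then $\xi-x$ is $\tau$-sub-Gaussian if and only if $|\mathbb E_\nu\xi-x|_2^2\le2\tau^2D(\nu\|\mu)$ for all $\nu$. This follows from the Gibbs variational principle.
- **(F4)** For $B\in\mathcal B$, the gauge $|y|_B=\inf\{t>0:y\in tB\}$ satisfies $\mathbb E|G|_B^2\le C$ (Borell, 1974).

### Estimation procedure

Given $B\in\mathcal B$, let
$$\hat\theta_B\in\arg\min_{\theta\in\Theta}|Y-\theta|_B .\tag{3}$$
This is a minimum distance estimator of the polyhedral type studied by Juditsky and Nemirovski (2020).

For example, consider $p\times p$ matrices satisfying the tail condition of order $\alpha$ of Cai, Zhang and Zhou, under the operator norm. Let $B$ consist of the matrices whose $k$-banded part has norm at most $C(\sqrt k+\sqrt{\log p})$. Then $r(B)\lesssim\sigma(\sqrt k+\sqrt{\log p})+k^{-\alpha}$. With $\sigma=n^{-1/2}$ and $k\asymp n^{1/(2\alpha+1)}$, this is their rate. In general, the choice of $B$ plays the role of the choice of taper.

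## 3. Rate optimality under an arbitrary norm

### 3.1. Minimax upper bound

**Theorem 2.** *For every $B\in\mathcal B$, $\sup_\Theta\mathbb E\|\hat\theta_B-\theta\|^2\le Cr(B)^2$. This remains true if $G$ is replaced by any 1-sub-Gaussian noise, whose law may depend on $\theta$.*

*Proof.* The set $\Theta-\Theta$ is star-shaped about the origin, so
$$\|\Delta\|\le r(B)\max\{1,|\Delta|_B/\sigma\}\qquad\text{for all }\Delta\in\Theta-\Theta.\tag{4}$$
By (3), $|\hat\theta_B-\theta|_B\le2|Y-\theta|_B$. Apply (4), (F1) and (F4). ∎

The same three facts show that
$$\mathbb E\|\Delta\|^2\le C(1+\tau^2)w^2\quad\text{for every $\tau\sigma$-sub-Gaussian $\Delta$ with values in }\Theta-\Theta.\tag{5}$$

### 3.2. Minimax lower bound

**Theorem 3.** *Every estimator $T$ satisfies $\sup_\Theta\mathbb E\|T-\theta\|\ge e^{-C\sqrt L}w$.*

Theorems 2 and 3 imply Theorem 1. For the proof of Theorem 3, rescale so that $\sigma=1$, assume $w>0$, and put $R=\sup_\Theta\mathbb E\|T-\theta\|$.

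Let $\Theta'=\Theta-\Theta=\Theta+\Theta$. If $|x|\le|u|+|v|$ with $u,v\in\Theta$, we may divide each coordinate of $x$ in the proportion $|u_e|:|v_e|$. Thus $\Theta'$ is solid, and each $x\in\Theta'$ has a splitting
$$x=x^1+x^2,\qquad x^1,x^2\in\Theta,\qquad|x^1|+|x^2|=|x|.\tag{6}$$
Fix one splitting for each $x$.

For $x\in\Theta$, the hypotheses $0$ and $x/(1+|x|_2)$ are within total variation distance $1/2$. The two-point bound and (6) give
$$\|x\|\le4R(1+|x|_2)\ \text{ on }\Theta,\qquad\|x\|\le8R(1+|x|_2)\ \text{ on }\Theta'.\tag{7}$$

#### 3.2.1. Construction of the prior

The first lemma is a converse to (5).

**Lemma 1.** *There is a symmetric, finitely valued, 1-sub-Gaussian $X\in\Theta'$ with $\|X\|\ge w/9$.*

Let $\mathcal X$ be the class of finitely valued 1-sub-Gaussian vectors with values in $\Theta'\cap\{|x|_2\le2N\}$. Define
$$V(H)=\sup\big\{\mathbb E\,\|\mathbb E[X\mid Z]\|:\ X\in\mathcal X,\ Z\text{ finitely valued},\ I(X;Z)\le H\big\}.$$

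Take $X$ from Lemma 1 and set it to zero when $|X|_2>2N$. This event has probability at most $1/4$, and by symmetry the new vector is still 1-sub-Gaussian. By the usual net argument, the dual unit ball contains at most $5^N$ functionals whose maximum at any $x$ is at least $\|x\|/2$. Taking $Z$ to be a maximizing functional at $X$ gives
$$w\le24\,V(2N).\tag{8}$$

The next two lemmas modify a pair $(X,Z)$.

**Lemma 2.** *Let $X\in\mathcal X$ and let $Z$ be finitely valued. There is a finitely valued $Z^+$ that determines $Z$ and has the following properties. With $x=\mathbb E[X\mid Z^+]$, the vector $X-x$ is $\sqrt2$-sub-Gaussian given $Z^+$, and $\mathbb E|x|_2^2\le4I(X;Z)$.*

**Lemma 3.** *Let $X$ be finitely valued with mean $x$, and suppose $X-x\preceq\kappa G$. There is a function $\theta$ of $X$ such that $|\theta|\le|X|$, $\theta-x\preceq\kappa G$, and each coordinate $\theta_e$ is either always nonnegative or always nonpositive.*

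The last lemma explains why fixed signs matter.

**Lemma 4.** *Let $A\in[0,b]^m$ be finitely valued with law $\mu$, where $b\ge1$ and $m\ge2$. Suppose that, for some $h\ge1$ and $\beta>0$,*
$$|\mathbb E_\nu A|_2^2\le h+\beta D(\nu\|\mu)\quad\text{for all }\nu .$$
*If $\delta^2\beta\log(mb^2)\le1/2$ and $G\sim N(0,I_m)$ is independent of $A$, then*
$$D\big(\mathcal L(\delta A+G)\,\|\,N(0,I_m)\big)\le4\delta^2h .$$

Now fix $H\ge1$ and a pair $(X,Z)$ admissible in $V(H)$. Apply Lemma 2. Then apply (F1) and Lemma 3 conditionally on each value of $Z^+$, with $\kappa=\sqrt2C_0$. We obtain a finitely valued $\theta\in\Theta'\cap\{|x|_2\le2N\}$ with three properties.

- **(a)** $\mathbb E[\theta\mid Z^+]=x$, $\ \mathbb E|x|_2^2\le4H$, and $\mathbb E\|x\|\ge\mathbb E\|\mathbb E[X\mid Z]\|$.
- **(b)** Given $Z^+$, the coordinates of $\theta$ have fixed signs and $\theta-x$ is $\kappa$-sub-Gaussian.
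- **(c)** Unconditionally, $\theta$ is $C_1$-sub-Gaussian, where $C_1=\sqrt{1+\kappa^2}$.

Property (c) follows from (b), since $x$ is 1-sub-Gaussian by Jensen's inequality.

Split $\theta=\theta^1+\theta^2$ as in (6). For $0<\delta\le1$, consider two observations with independent noises and the resulting estimator:
$$\mathbf Y=(Y^1,Y^2)=(\delta\theta^1+G^1,\ \delta\theta^2+G^2),\qquad\hat\theta=\frac{T(Y^1)+T(Y^2)}{\delta} .$$
Since $\delta\theta^i\in\Theta$,
$$\mathbb E\big[\|\hat\theta-\theta\|\,\big|\,\theta\big]\le2R/\delta.\tag{9}$$

Condition on $Z^+=z$. Let $\mu_z$ be the conditional law of $\theta$, and put $A=(|\theta^1|,|\theta^2|)$. Because the signs are fixed, (F3) gives
$$|\mathbb E_\nu A|_2^2\le|\mathbb E_\nu\theta|_2^2\le2|x|_2^2+4\kappa^2D(\nu\|\mu_z).\tag{10}$$
Apply Lemma 4 with $m=b=2N$, $\beta=4\kappa^2$ and $h=1+2|x|_2^2$. For $\delta^2\le\delta_0^2:=1/(6\beta\log(2N))$, it yields
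$$\mathbb E\,D\big(\mathcal L(\mathbf Y\mid Z^+)\,\|\,N(0,I_{2N})\big)\le4\delta^2(1+8H)\le36\delta^2H.\tag{11}$$
The left side is an upper bound for $I(Z^+;\mathbf Y)$.

#### 3.2.2. A recursion over information levels

Draw $\theta'$ from the conditional law of $\theta$ given $\mathbf Y$, using fresh randomness. The pairs $(\theta',\mathbf Y)$ and $(\theta,\mathbf Y)$ have the same law. Hence (9) gives $\mathbb E\|\theta-\theta'\|\le4R/\delta$, and so
$$\mathbb E\big\|x-\mathbb E[\theta'\mid Z^+]\big\|\le4R/\delta .$$
By (c), $\theta'/C_1\in\mathcal X$. By (11) and the data processing inequality, $I(\theta';Z^+)\le36\delta^2H$. Taking the supremum over $(X,Z)$, we obtain
$$V(H)\le C_1V(36\delta^2H)+4R/\delta\qquad(H\ge1,\ \delta\le\delta_0).\tag{12}$$

To end the recursion, we show that
$$V(1)\le C\sqrt L\,R.\tag{13}$$
Use the construction above with $H=1$, and fix $z$. Let $u$ be the largest number such that $\mu_z(\|\theta\|\ge u)\ge1/N$. Let $\tilde\mu$ be $\mu_z$ conditioned on this event.

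For $\nu\ll\tilde\mu$ we have $D(\nu\|\mu_z)\le D(\nu\|\tilde\mu)+\log N$. By (10), Lemma 4 therefore applies to $\tilde\mu$ with $\tilde h=1+2|x|_2^2+\beta\log N$. Choose $\delta^2=\min\{\delta_0^2,1/(8\tilde h)\}$. By Pinsker's inequality, the laws of $\mathbf Y$ under $\tilde\mu$ and under $\theta=0$ are within total variation distance $1/2$.

If $u>0$, consider the test that rejects $\theta=0$ when $\|\hat\theta\|\ge u/2$. By (9), each of its error probabilities is at most $4R/(\delta u)$. Their sum is at least $1/2$, so
$$u\le16R/\delta\le CR\,(|x|_2+\sqrt L).$$
Since $\mu_z(\|\theta\|>u)<1/N$, inequality (7) gives
$$\|x\|\le\mathbb E_{\mu_z}\|\theta\|\le u+8R(1+2N)/N .$$
Averaging over $z$ and using (a) proves (13).

*Proof of Theorem 3.* Take $\delta^2=ce^{-\sqrt L}$, with $c$ so small that $\delta\le\delta_0$ and $36\delta^2\le e^{-\sqrt L}$. After $J\le\sqrt L+1$ applications of (12), the level $2N$ has been reduced to at most one. By (8) and (13),
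$$w\le24\,C_1^J\big(V(1)+4JR/\delta\big)\le e^{C\sqrt L}R .\qquad∎$$

### 3.3. Discussion

Theorems 2 and 3 show that, over a solid set, Gaussian white noise is as hard as the worst sub-Gaussian noise, up to the factor $N^{o(1)}$. They also reduce both bounds to certificates. A convex set $B$ certifies an upper bound. By (5), any sub-Gaussian vector in $\Theta-\Theta$ certifies a lower bound, and no likelihood computation is needed.

As an application, we show that a sparsity constraint is as hard as its convex relaxation under *every* norm. Let $\sigma=1$, let $\mathcal S$ be a family of at most $N$ sets of coordinates, and let $M\ge1$ and $s\ge3L$. Define
$$\Theta_0=\{\theta:|\theta|_\infty\le M,\ \#\{e\in S:\theta_e\ne0\}\le s\ \text{ for all }S\in\mathcal S\},$$
$$\Theta_1=\Big\{\theta:|\theta|_\infty\le1,\ \sum_{e\in S}|\theta_e|\le s\ \text{ for all }S\in\mathcal S\Big\}.$$
When $\mathcal S$ consists of the rows of a symmetric matrix, $\Theta_0$ is the exact sparsity constraint of Cai and Zhou (2012).

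**Corollary 1.** *For every seminorm, $c\,w(\Theta_1)\le w(\Theta_0)\le C\sqrt L\,w(\Theta_1)$. Hence the minimax risks over $\Theta_0$ and $\Theta_1$ agree up to a factor $e^{C\sqrt L}$.*

*Proof.* Let $B\in\mathcal B$. For large $C$, the set $B'=C(B\cap[-\sqrt L,\sqrt L]^N)$ belongs to $\mathcal B$. Every $\Delta\in(\Theta_0-\Theta_0)\cap B'$ satisfies $\Delta/(2C\sqrt L)\in\Theta_1\cap B$. This proves the second inequality.

For the first, let $\Delta\in(\Theta_1-\Theta_1)\cap B$, and let $r_0$ denote $r(B)$ for $\Theta_0$. Draw independent variables $\xi_e$ equal to $\operatorname{sign}\Delta_e$ with probability $|\Delta_e|/12$ and to zero otherwise. Then $\mathbb E\xi=\Delta/12$, and $\mathbb E|\xi|_B\le C$ by Hoeffding's lemma, (F1) and (F4). Chernoff's bound gives $\mathbb P(\xi\notin\Theta_0)\le N(e/6)^s\le1/N$.

Each coordinate vector lies in $\Theta_0\cap2B$, because $B$ contains the Euclidean ball of radius $1/2$. Hence $\|\xi\|\le2Nr_0$ always. Applying (4) on the event $\xi\in\Theta_0$, we get $\|\Delta\|/12\le\mathbb E\|\xi\|\le Cr_0$. ∎

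**Remark 1.** Solidity cannot simply be dropped. In $\mathbb R^{1+2m}$, let $\Theta$ consist of the vectors $\lambda(1,\varepsilon,0)$ and $\lambda(-1,0,\varepsilon)$ with $\lambda\in[0,1]$ and $\varepsilon\in\{\pm1\}^m$. Take $\|\theta\|=|\theta_1|$ and $\sigma=1$. The uniform law on the vectors with $\lambda=1$ is 1-sub-Gaussian, so $w\ge c$ by (5). But the squared lengths of the two blocks of $Y$ estimate $\theta_1$ with error $O(m^{-1/4})$.

**Remark 2.** Lemma 2 is related to the entropy-based decompositions of measures of Austin (2019) and Eldan (2020). Lemma 4 starts from the second moment method, as used for combinatorial classes by Addario-Berry et al. (2010). Its hypothesis resembles the spread condition used in the posterior resampling argument of Mossel et al. (2025).

We do not know whether $e^{C\sqrt L}$ can be replaced by a power of $L$ for all norms. We also make no claim that (3) is computable in polynomial time.

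## 4. Rate optimality under norms of type 2

The factor $e^{C\sqrt L}$ comes from the constant $C_1$ in (12). It can be removed when the norm contracts under averaging. Let $T_2\ge1$ be a constant such that
$$\mathbb E\Big\|\sum_i\varepsilon_ix_i\Big\|^2\le T_2^2\sum_i\|x_i\|^2$$
for all vectors $x_i$ and independent random signs $\varepsilon_i$. One may take $T_2=1$ for a linear functional and $T_2=C\sqrt q$ for the $\ell_q$ and Schatten $q$-norms with $q\ge2$. For the operator norm on $p\times p$ matrices, $T_2=C\sqrt{1+\log p}$.

**Theorem 4.** *Every estimator $T$ satisfies $\sup_\Theta\mathbb E\|T-\theta\|\ge w/(CT_2L^2)$.*

*Proof.* Keep the construction of Section 3.2.1, and write $x=x(Z^+)$. Given $Z^+$, draw $k$ independent copies of $(\theta,\mathbf Y)$, independently of $X$. Let $\mathcal Y$ collect the $k$ observations, and let $\hat x$ be the average of the $k$ estimates $\hat\theta$.

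By (c) and (5), $\mathbb E\|\theta-x\|^2\le Cw^2$. Symmetrization, the type inequality and (9) give
$$\mathbb E\|\hat x-x\|\le\eta:=2R/\delta+CT_2w/\sqrt k .$$
Take $k\ge CL$ and $\delta^2=1/(72k)$, so that $\delta\le\delta_0$. Divergences add over conditionally independent copies, so (11) gives $I(Z^+;\mathcal Y)\le H/2$.

Draw $Z'$ from the conditional law of $Z^+$ given $\mathcal Y$. Then $\mathbb E\|x(Z^+)-x(Z')\|\le2\eta$. Since $X\to Z^+\to\mathcal Y\to Z'$ is a Markov chain, we have $I(X;Z')\le H/2$ and $\mathbb E[X\mid Z']=\mathbb E[x(Z^+)\mid Z']$. Therefore
$$\mathbb E\|\mathbb E[X\mid Z']\|\ge\mathbb E\|x(Z')\|-2\eta=\mathbb E\|x\|-2\eta .$$
This proves $V(H)\le V(H/2)+2\eta$ for $H\ge1$. Iterating at most $CL$ times, and using (8) and (13),
$$w\le CL\sqrt k\,R+CLT_2w/\sqrt k .$$
Choose $k$ to be a sufficiently large multiple of $T_2^2L^2$. ∎

## 5. Estimation of the covariance matrix

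Let $\Gamma\subset\{1,\dots,p\}^2$ be symmetric, and suppose that each row $\Gamma_i=\{j:(i,j)\in\Gamma\}$ has at most $d$ elements. Identify a symmetric matrix supported on $\Gamma$ with the vector of its entries on and above the diagonal.

Let $\Theta$ be a compact solid set of such matrices, each of operator norm at most $1/2$. We observe $n\ge2$ independent vectors from $N(0,\Sigma)$, where $\Sigma=I+\Delta$ and $\Delta\in\Theta$. Put $w_n=w(\Theta,n^{-1/2})$.

**Theorem 5.** *If $d+\log p\le n$, then for every seminorm on matrices,*
$$e^{-C\sqrt{\log(np)}}\,w_n^2\le\inf_{\hat\Sigma}\sup_{\Delta\in\Theta}\mathbb E\|\hat\Sigma-\Sigma\|^2\le Cw_n^2 .$$

The theorem covers every such solid class when $p\le n/2$. It also covers banded, lattice and graph-supported classes with $p$ exponentially large. It does not cover unknown supports with $p\gg n$.

*Proof of the upper bound.* Let $S$ be the uncentered sample covariance matrix, and apply (3) to the restriction $Y$ of $S-I$ to $\Gamma$. By the proof of Theorem 2, it suffices to show that $\mathbb E|Y-\Delta|_B^2\le C/n$.

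Let $S'$ be an independent copy of $S$. Then $S-S'$ has the law of $(UV^T+VU^T)/n$, where $U$ and $V$ are independent $p\times n$ matrices with independent $N(0,\Sigma)$ columns. Given $V$, the restriction of this matrix to $\Gamma$ is a centered Gaussian vector. Its covariance is at most $6n^{-2}\max_i\|V_{\Gamma_i}\|_{\rm op}^2$ times the identity, where $V_{\Gamma_i}$ consists of the rows indexed by $\Gamma_i$. The standard Gaussian norm bound gives
$$\mathbb E\max_i\|V_{\Gamma_i}\|_{\rm op}^2\le C(n+d+\log p)\le Cn .$$
Jensen's inequality, Anderson's inequality and (F4) finish the proof.

*Proof of the lower bound.* We simulate the sample from model (1). For reductions of this kind between spiked models, see Brennan and Bresler (2019) and Bresler and Harbuzova (2025).

Let $J=\lceil C\log(np)\rceil$, $\tau=Cn$ and $m=2J\tau$. Observe $\Delta$ in model (1) with $\sigma=m^{-1/2}$. By adding independent Gaussian noise, split each coordinate into $2J$ independent observations of variance $1/\tau$. This gives independent matrices $Y_t=\Delta+G_t/\sqrt\tau$ for $0\le t<J$, where $G_t$ has independent standard normal entries on $\Gamma$ and is zero elsewhere.

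Start from the $p\times n$ matrix $Z_0=0$ and set $Z_{t+1}=Y_tZ_t+\Xi_t'$. Here the rows of $\Xi_t'$ are drawn independently, the $i$th from
$$N\big(0,\ I_n-\tau^{-1}Z_{t,\Gamma_i}^TZ_{t,\Gamma_i}\big).$$
Stop, with output zero, if one of these matrices is not positive semidefinite. Until this happens,
$$Z_{t+1}=\Delta Z_t+\Xi_t ,$$
where $\Xi_t$ has independent standard normal entries and is independent of the past. The columns of this autoregression have covariance at most $\frac43I$. Hence the probability of stopping is at most $Jpe^{-c\tau}$.

The stationary autoregression has lag $j$ covariance $\Delta^j(I-\Delta^2)^{-1}$. In the stationary case, the columns of
$$U=\tfrac12(Z_J+Z_{J-1}-Z_{J-2}-Z_{J-3})$$
would therefore have covariance
$$\tfrac14(4I+2\Delta-4\Delta^2-2\Delta^3)(I-\Delta^2)^{-1}=I+\Delta/2 .$$
Starting from zero changes this covariance by at most $C4^{-J}$ in operator norm. With large enough constants, $U$ is thus within total variation distance $\epsilon=c(np)^{-2}$ of a sample of size $n$ from $N(0,I+\Delta/2)$.

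Let $\hat\Sigma$ have maximal risk $\rho=\sup_\Theta\mathbb E\|\hat\Sigma-\Sigma\|$. At the cost of doubling $\rho$, we may assume that $\hat\Sigma-I\in\Theta$. Let $R$ be the maximal risk of $2(\hat\Sigma(U)-I)$ in model (1). Since $\Delta/2\in\Theta$, the rescaled form of (7) gives
$$R\le4\rho+3\epsilon\sup_\Theta\|\Delta\|\le4\rho+12\epsilon(1+\sqrt{mp})R .$$
For small $c$ this yields $R\le8\rho$. Finally, Theorem 3 and star-shapedness give
$$R\ge e^{-C\sqrt L}\,w(\Theta,m^{-1/2})\ge e^{-C\sqrt L}\sqrt{n/m}\;w_n .$$
Since $N\le p^2$ and $m\le Cn\log(np)$, the result follows. ∎

## 6. Proofs of auxiliary lemmas

*Proof of Lemma 1.* Let $\mathcal A_0$ be a finite Euclidean $1/2$-net of the compact set $\mathcal A=\{\Delta\in\Theta':\|\Delta\|\ge w/3\}$, with $\mathcal A_0\subset\mathcal A$. Put $f_t(x)=e^{-|t|_2^2/2}\cosh\langle t,x\rangle$.

Suppose that some convex combination $F$ of the functions $f_t$ exceeds $2$ everywhere on $\mathcal A_0$. Let $B=\{F\le2\}$. Since $\mathbb EF(G)=1$, we have $B\in\mathcal B$. Since $F(x)\le e^{|x|_2^2/2}$, the set $B$ contains the Euclidean unit ball. If some $\Delta\in\Theta'\cap B$ had $\|\Delta\|\ge2w/3$, then $\Delta/2\in\mathcal A$, and a nearest net point would lie in $B/2+B/2=B$. This is impossible. So $r(B)\le2w/3$, which contradicts (2).

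By separation in $\mathbb R^{\mathcal A_0}$, there is a law on $\mathcal A_0$ under which every $f_t$ has mean at most $2$. Draw a point from this law and multiply it by a random sign. The resulting vector $X_0$ satisfies
$$\mathbb Ee^{\langle t,X_0\rangle}=\mathbb E\cosh\langle t,X_0\rangle\le2e^{|t|_2^2/2}.$$
For $|t|_2\ge1$ this is at most $e^{3|t|_2^2}$. For $|t|_2<1$ the same bound follows from the case $|t|_2=1$ and the inequality $\cosh(\lambda a)-1\le\lambda^2(\cosh a-1)$ for $0\le\lambda\le1$. Take $X=X_0/3$. ∎

*Proof of Lemma 2.* Let $\mu$ be the law of $X$ and $\mu_z$ its law given $Z=z$. For $\nu\ll\mu$, write
$$m(\nu)=\mathbb E_\nu X,\qquad f(\nu)=\tfrac14|m(\nu)|_2^2-D(\nu\|\mu).$$
By (F3), $f(\nu)\le-|m(\nu)|_2^2/4$.

For each $z$, choose a finite decomposition $\mu_z=\sum_i\lambda_i\nu_i$, with all $\lambda_i>0$, that maximizes $\sum_i\lambda_if(\nu_i)$. A maximizer exists by continuity and Carathéodory's theorem. Let $Z^+=(Z,i)$ be the corresponding label. Comparison with the trivial decomposition gives
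$$\tfrac14\sum_i\lambda_i|m(\nu_i)|_2^2\le-f(\mu_z)\le D(\mu_z\|\mu).$$
Averaging over $z$ yields $\mathbb E|x|_2^2\le4I(X;Z)$.

Now let $\nu=\nu_i$ and $\nu'\ll\nu$. For small $\varepsilon>0$, write $\nu=\varepsilon\nu'+(1-\varepsilon)\nu_\varepsilon$. Maximality implies
$$\varepsilon f(\nu')+(1-\varepsilon)f(\nu_\varepsilon)\le f(\nu).$$
Differentiating at $\varepsilon=0$ gives $\frac14|m(\nu')-m(\nu)|_2^2\le D(\nu'\|\nu)$. By (F3), $X-m(\nu)$ is $\sqrt2$-sub-Gaussian under $\nu$. ∎

*Proof of Lemma 3.* After changing the signs of some coordinates, assume $x\ge0$. Let $X$ take the values $u_i$ with probabilities $p_i>0$. Identify a function $\theta$ of $X$ with its list of values $(\theta_i)$, and define
$$\mathcal C=\{\theta:0\le\theta_i\le|u_i|\text{ for all }i\},\qquad\mathcal D=\{\theta:\theta-x\preceq\kappa G\}.$$
The set $\mathcal C$ is compact and convex, and $\mathcal D$ is closed and convex. We must show that they intersect. If they do not, there are vectors $a_i$ such that
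$$\min_{\mathcal C}\sum_ip_i\langle a_i,\theta_i\rangle>\sup_{\mathcal D}\sum_ip_i\langle a_i,\theta_i\rangle.\tag{14}$$

Let $b_i=\min(a_i,0)$, taken coordinatewise. The left side of (14) equals $\sum_ip_i\langle b_i,|u_i|\rangle$. Using $b_i\le0$, $b_i\le a_i$ and $x\ge0$, we get
$$\sum_ip_i\langle b_i,|u_i|\rangle\le\sum_ip_i\langle b_i,u_i\rangle\le\sum_ip_i\langle a_i,x\rangle+\sum_ip_i\langle b_i,u_i-x\rangle.\tag{15}$$
The map $a\mapsto\min(a,0)$ is a Euclidean contraction. For any real numbers $m_i$, the hypothesis and (F2) therefore give
$$\begin{aligned}\sum_ip_i\langle b_i,u_i-x\rangle&\le\mathbb E\max_j\big(\langle b_j,X-x\rangle+m_j\big)-\sum_ip_im_i\\&\le\mathbb E\max_j\big(\kappa\langle a_j,G\rangle+m_j\big)-\sum_ip_im_i .\end{aligned}$$

By Kantorovich duality, the infimum of the last expression over $(m_i)$ equals $\kappa\,\mathbb E\langle a_\iota,G\rangle$ for some coupling of $G$ with an index $\iota$ of law $(p_i)$. Set $\theta_i^*=x+\kappa\,\mathbb E[G\mid\iota=i]$. By Jensen's inequality, $\theta^*\in\mathcal D$. The right side of (15) is then at most $\sum_ip_i\langle a_i,\theta_i^*\rangle$, which contradicts (14). ∎

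*Proof of Lemma 4.* Let $A'$ be an independent copy of $A$. The divergence in the lemma is at most the logarithm of the second moment of the likelihood ratio, and that moment equals $\mathbb E\exp(\delta^2\langle A,A'\rangle)$.

For $\mathbf e=(e_1,\dots,e_k)\in\{1,\dots,m\}^k$, put $A_{\mathbf e}=A_{e_1}\cdots A_{e_k}$ and $q_{\mathbf e}=\mathbb EA_{\mathbf e}$. Since $A\ge0$, the formula $d\nu_{\mathbf e}=(A_{\mathbf e}/q_{\mathbf e})\,d\mu$ defines a probability measure whenever $q_{\mathbf e}>0$. With $M_k=\mathbb E\langle A,A'\rangle^k$, we have
$$M_k=\sum_{\mathbf e}q_{\mathbf e}^2,\qquad M_{k+1}=\sum_{\mathbf e:\,q_{\mathbf e}>0}q_{\mathbf e}^2\,|\mathbb E_{\nu_{\mathbf e}}A|_2^2 .$$

Write $\Lambda=\log(mb^2)$. If $q_{\mathbf e}\ge(mb)^{-k}$, the density of $\nu_{\mathbf e}$ is at most $e^{k\Lambda}$, so $|\mathbb E_{\nu_{\mathbf e}}A|_2^2\le h+\beta\Lambda k$. The other terms occur only for $k\ge1$, and they contribute at most $m^k(mb)^{-2k}mb^2\le1$ in total. Thus
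$$M_{k+1}\le(h+\beta\Lambda k)M_k+1 .$$
Since $h\ge1$, induction gives $M_k\le\prod_{j=0}^{k-1}(2h+\beta\Lambda j)$. Summing the binomial series and using $\delta^2\beta\Lambda\le1/2$,
$$\mathbb Ee^{\delta^2\langle A,A'\rangle}\le(1-\delta^2\beta\Lambda)^{-2h/(\beta\Lambda)}\le e^{4\delta^2h}.\qquad∎$$
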